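\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\lspan}{\mathop{\rm span}\nolimits}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,{\textup d}}

\theoremstyle{plain}
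\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Global exact controllability of the 1D nonlinear Schr\"odinger
equation with Dirichlet boundary conditions and one bilinear control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all the bilinear control fields $Q$ of class $H^3$ for which the
cubic Schr\"odinger equation on $(0,1)$ with Dirichlet boundary conditions is
globally exactly controllable in $H^3_{(0)}$. Whatever the sign and the size
of the nonlinearity, controllability holds if and only if $Q'$ is non-zero at
one of the endpoints and $Q$ is not symmetric about the midpoint. In
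particular, one scalar control is enough, for instance with $Q(x)=x$ or
$Q(x)=x^2$. If the field also contains the first two cosine modes, then the
control time can be prescribed arbitrarily, and the nonlinearity can be any
odd power. The main step is an accessibility theorem: every state is the
starting point of an arbitrarily short trajectory along which the linearised
equation is exactly controllable. It is combined with Poincar\'e recurrence
for the first result and with a saturation argument for the second.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{S:0}

This paper is concerned with the nonlinear Schr\"odinger (NLS) equation
\begin{gather}
 i\p_t\psi=-\p_{xx}^2\psi+\kappa|\psi|^2\psi+\lag u(t),Q(x)\rag\psi,
 \quad x\in I=(0,1),\label{0.1}\\
 \psi(t,0)=\psi(t,1)=0.\label{0.2}
\end{gather}
The number $\kappa\in\R$ and the field $Q=(Q_1,\dots,Q_q):I\to\R^q$ are
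fixed, and $u\in L^2([0,T];\R^q)$ is the control. We ask for which fields any
state can be steered exactly to any other state of the same mass.

Let $A=-\p_{xx}^2$ be the Dirichlet Laplacian, with eigenfunctions
$\phi_k=\sqrt2\sin(k\pi x)$ and eigenvalues $\la_k=k^2\pi^2$, $k\ge1$, and
let $H^s_{(0)}$ be the domain of $A^{s/2}$. We work in
$$
 H=H^3_{(0)}=\{\psi\in H^3(I;\C):\ \psi=\psi''=0\text{ at }x=0,1\},
$$
and we set $\Sigma=\{\psi\in H:\|\psi\|_{L^2}=1\}$ and
$\QQ=\lspan_\R\{Q_1,\dots,Q_q\}$. For $\psi_0\in\Sigma$, the reachable set
$\aA_T(\psi_0)\subset\Sigma$ consists of the values $\psi(T)$ of the solutions
$\psi\in C([0,T];H)$ with $\psi(0)=\psi_0$ and $u\in L^2([0,T];\R^q)$. The
equation is \emph{globally exactly controllable} if
$\bigcup_{T>0}\aA_T(\psi_0)=\Sigma$ for every $\psi_0\in\Sigma$.

\begin{mt}
Let $\kappa\in\R$, $q\ge1$, and $Q\in H^3(I;\R^q)$.
\begin{enumerate}
\item[\rm(a)] The problem \eqref{0.1}, \eqref{0.2} is globally exactly
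controllable if and only if
\begin{equation}\label{0.3}
 |Q'(0)|+|Q'(1)|\neq0\qquad\text{and}\qquad Q(x)\not\equiv Q(1-x).
\end{equation}
In that case, given $\psi_0,\psi_1\in\Sigma$, we have
$\psi_1\in\aA_T(\psi_0)$ for all sufficiently large~$T$.
\item[\rm(b)] If \eqref{0.3} holds and $\QQ$ contains $\cos(\pi x)$ and
$\cos(2\pi x)$, then $\aA_T(\psi_0)=\Sigma$ for every $T>0$ and every
$\psi_0\in\Sigma$.
\end{enumerate}
\end{mt}

Part~(b) is proved for the nonlinearity $\kappa|\psi|^{2p}\psi$ with an
arbitrary integer $p\ge1$; see Theorem~\ref{T:small}. Under \eqref{0.3}
alone, the time cannot in general be taken small; see Remark~\ref{R:time}.

Our starting point is the theorem of Duca and Nersesyan~\cite{DN-22}. They
assume that $\QQ$ contains $\mathbf 1$, $\cos(\pi x)$, $\cos(2\pi x)$, and a
function $\mu$ with
\begin{equation}\label{0.4}
 \Big|\int_0^1\mu\phi_1\phi_k\dd x\Big|\ge ck^{-3},\quad k\ge1,
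\end{equation}
for some $c>0$, and they prove exact controllability in any time in a
neighbourhood of $\phi_1$, for $\kappa$ outside an at most countable set.
They leave open the exceptional values of $\kappa$ and the global problem.
Inequality \eqref{0.4} forces $\mu'(0)\ne\pm\mu'(1)$ (see \eqref{coef}), so it
implies \eqref{0.3}. Thus part~(b) answers both questions under weaker
assumptions, and part~(a) shows that the direction $\mu$ alone already gives
global controllability.

For the linear equation, $\kappa=0$, the obstruction found by Ball, Marsden,
and Slemrod~\cite{BMS-82} rules out exact controllability in any space on
which multiplication by $Q$ is bounded. For $Q(x)=x$, positive results near
and between eigenstates are due to Beauchard~\cite{B-05} and Beauchard and
Coron~\cite{BC-06}. Condition \eqref{0.4} and the smoothing effect which makes
$H$ the natural phase space come from Beauchard and Laurent~\cite{BL-10}.
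Global exact controllability in large time was obtained for generic fields by
Nersesyan~\cite{N-10} and Morancey and Nersesyan~\cite{MN-15}. As far as we
know, the criterion \eqref{0.3} is new even for $\kappa=0$.

For $\kappa\ne0$, local exact controllability with one control is proved
in~\cite{BL-10} for Neumann boundary conditions, and by Beauchard, Lange, and
Teismann~\cite{BLT-15} for a box of variable length. The known global results
concern the circle and use five controls, two of which have singular
profiles. Nersesyan~\cite{N-26a,N-26b} proves global exact controllability in
$H^2$ in any time for defocusing or weakly focusing nonlinearities. Buffe,
Duca, and Robert~\cite{BDR-26} connect, at low regularity and in any time,
eigenmodes and a large class of states without zeros. Those works develop the
phase control of Duca and Nersesyan~\cite{DN-21} and the transport method of
Beauchard and Pozzoli~\cite{BP-24}, and they rely on a saturating family of
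Fourier modes. Part~(b) is a Dirichlet counterpart of them, with three
controls and no restriction on $\kappa$ or on the states. In part~(a) no
saturating family is available, and a different method is needed.

In finite dimension, an accessible system with recurrent drift is
controllable; see Krener~\cite{K-74}, Lobry~\cite{L-74}, and
Bonnard~\cite{Bo-81}, as well as Hairer~\cite{H-05} for a probabilistic
approach. We carry out this scheme in~$\Sigma$. To get accessibility we look,
as in Coron's return method~\cite{C-07}, for a trajectory with controllable
linearisation. The resolving operator of the linearised equation is an
explicit moment operator plus a compact one; the idea of such a splitting is
taken from~\cite{DN-22}, where it is used at the ground state. Along suitable
trajectories its image therefore has finite codimension, and, following
Krener, we choose a trajectory for which the codimension is minimal. A missing
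direction then stays missing under \emph{every} continuation of the control.
Differentiating this property with respect to the control gives a linear
relation between the boundary traces of the missing direction and those of
the state. Finally, a large impulse sends the state to high frequencies, where
the nonlinearity is negligible, and turns the boundary relation into an
interior one. If $Q$ is not symmetric, the only missing direction left is the
one due to the conservation of mass.

Recurrence comes from an invariant measure of the type constructed by
Zhidkov~\cite{Z-01}, restricted to the sphere. This uses the higher
conservation laws of the cubic equation, and we do not know whether part~(a)
holds for other powers. Nor do we determine which scalar fields allow
controllability in small time.

\subsubsection*{Notation}

All the function spaces are regarded as real vector spaces, and $J_T=[0,T]$.

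\smallskip\noindent
$\lag f,g\rag_{L^2}=\Re\int_If\bar g\dd x$ and
$\omega(f,g)=\Im\int_If\bar g\dd x$; $\|\cdot\|$ is the norm of $L^2(I)$.

\smallskip\noindent
$\tilde f(x)=f(1-x)$, and $\tilde f'$ is the derivative of $\tilde f$.

\smallskip\noindent
$(f)_k=\int_If\phi_k\dd x$ and $\Pi_nf=\sum_{k\le n}(f)_k\phi_k$. The elements
of $\bigcup_n\Pi_nH$ are called sine polynomials.

\smallskip\noindent
$H^s_{(0)}$, $s\in\R$, has the norm $\|f\|_{(s)}^2=\sum_k\la_k^s|(f)_k|^2$. It
is identified with the odd part of $H^s(\T)$, where $\T=\R/2\Z$. We put
$H^\infty_{(0)}=\bigcap_sH^s_{(0)}$. Every continuous linear functional on $H$
equals $\omega(\cdot,\zeta)$ for a unique $\zeta\in H^{-3}_{(0)}$.

\smallskip\noindent
$Gf(t)=\int_0^te^{-i(t-s)A}f(s)\dd s$.

\section{Controllability of the linearised equation}\label{S:1}

Let $p\ge1$ be an integer and $Q\in H^3(I;\R^q)$. From now on we consider
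\begin{equation}\label{nls}
 i\p_t\psi=A\psi+F(\psi)+\lag u(t),Q\rag\psi,\qquad
 F(\psi)=\kappa|\psi|^{2p}\psi,
\end{equation}
and we write $\psi(t)=\Psi_t(\psi_0,u)$ for the solution with
$\psi(0)=\psi_0$. The equation is reversible: $\overline{\psi(T-t)}$ is a
solution with the control $u(T-t)$. The following facts are proved in
Section~\ref{S:3.1}.

\begin{proposition}\label{P:wp}
\begin{enumerate}
\item[\rm(i)] If $f\in L^2(J_T;H^3\cap H^1_0)$, then $Gf\in C(J_T;H)$ and
\begin{equation}\label{smooth}
 \|Gf\|_{C(J_T;H)}\le CT^{1/4}\|f\|_{L^2(J_T;H^3)},
\end{equation}
with $C$ uniform for bounded $T$.
\item[\rm(ii)] The pairs $(\psi_0,u)\in H\times L^2(J_T;\R^q)$ for which
\eqref{nls} has a solution in $C(J_T;H)$ form an open set. The solution is
unique, has constant $L^2$ norm, and is a real-analytic function of
$(\psi_0,u)$. It exists locally in time for all data and continues as long as
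its $L^\infty$ norm is bounded. If $u=0$ and $\psi_0\in H^\infty_{(0)}$, it is
smooth on $J_T\times\T$.
\item[\rm(iii)] If $p=1$, all the solutions are global, and the mapping
$(\psi_0,u)\mapsto\psi\in C(J_T;H)$ is Lipschitz on bounded sets.
\item[\rm(iv)] Let $g\in\QQ$, and let $u^\de$ be a constant control with
$\lag u^\de,Q\rag=-g/\de$. For $\psi_0,\zeta_0\in H$ and small $\de>0$, the
solution exists on $J_\de$, and
$$
 \Psi_\de(\psi_0,u^\de)\to e^{ig}\psi_0,\quad
 \p_\psi\Psi_\de(\psi_0,u^\de)\zeta_0\to e^{ig}\zeta_0
 \quad\text{in $H^2$ as $\de\to0$}.
$$
\end{enumerate}
\end{proposition}

The derivatives $\p_\psi\Psi_t$ and $\p_u\Psi_t$ are given by the linearised
equation
\begin{gather}
 i\p_t\xi=A\xi+W_1\xi+W_2\bar\xi+\lag v(t),Q\rag\psi,\label{lin}\\
 W_1=(p+1)\kappa|\psi|^{2p}+\lag u,Q\rag,\qquad
 W_2=p\kappa|\psi|^{2p-2}\psi^2.\nonumber
\end{gather}
We call it homogeneous when $v=0$. If $\xi\in C(J_T;H)$ solves \eqref{lin} and
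$\zeta\in C(J_T;H)$ solves the homogeneous equation, differentiation in time
gives
\begin{equation}\label{dual}
 \omega(\xi(T),\zeta(T))=\omega(\xi(0),\zeta(0))
 -\int_0^T\big\lag\lag v,Q\rag\psi,\zeta\big\rag_{L^2}\dd t.
\end{equation}

Throughout this section, we fix $\mu\in\QQ$ with $\mu'(1)\ne0$ and assume that
one of the following conditions holds:
$$
 \text{(H$_1$)}\quad p=1\ \text{ and }\ \mu\ne\tilde\mu;\qquad\qquad
 \text{(H$_2$)}\quad\cos(\pi x)\in\QQ.
$$

\begin{proposition}\label{P:acc}
For any $\psi_0\in\Sigma$ and $T>0$, there are $T'\in(0,T)$ and a control $u$
such that $\p_u\Psi_{T'}(\psi_0,u)$ maps $L^2(J_{T'};\R^q)$ onto the tangent
space of $\Sigma$ at $\Psi_{T'}(\psi_0,u)$. Consequently, $\aA_{T'}(\psi_0)$
is a neighbourhood of $\Psi_{T'}(\psi_0,u)$ in $\Sigma$.
\end{proposition}

The proof is prepared in Sections~\ref{S:1.1} and~\ref{S:1.2} and given in
Section~\ref{S:1.3}.

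\subsection{Controllability up to finitely many directions}\label{S:1.1}

Let $\psi\in C(J_T;H)$ be any solution of \eqref{nls}. Define
$L:L^2(J_T;\R)\to H$ by $Lv=\xi(T)$, where $\xi$ solves \eqref{lin} with
$\xi(0)=0$ and the source $v(t)\mu\psi$. For $f\in H^3\cap H^1_0$, three
integrations by parts give
\begin{equation}\label{coef}
 (k\pi)^3(f)_k=\sqrt2\big((-1)^kf''(1)-f''(0)\big)
 -\sqrt2\int_If'''\cos(k\pi x)\dd x.
\end{equation}
When $f=\mu\varphi$ with $\varphi\in H$, the boundary term equals
$$
 b_k(\varphi)=2\sqrt2\big((-1)^k\mu'(1)\varphi'(1)-\mu'(0)\varphi'(0)\big),
$$
which depends only on the parity of $k$. In the same way, we extend any pair
$\beta=(\beta_1,\beta_2)\in C(J_T;\C^2)$ by $\beta_{k+2}=\beta_k$, and we set
$$
 \LL[\beta]v=\sum_{k\ge1}\frac{\phi_k}{(k\pi)^3}
 \int_0^Te^{-i\la_k(T-t)}\beta_k(t)v(t)\dd t.
$$
By \eqref{bessel} below, $\LL[\beta]:L^2(J_T;\R)\to H$ has norm at most
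$C\|\beta\|_{L^\infty}$.

\begin{lemma}\label{L:comp}
Let
\begin{equation}\label{beta}
 \theta(t)=\int_0^t\!\!\int_IW_1\dd x\dd s,\qquad
 \beta_k(t)=e^{i\theta(t)}b_k(\psi(t)).
\end{equation}
Then the operator $L+ie^{-i\theta(T)}\LL[\beta]$ is compact.
\end{lemma}

\begin{proof}
{\it Step 1. Reduction.} The function $e^{i\theta}\xi$ solves \eqref{lin} with
the source $ve^{i\theta}\mu\psi$ and with $W_1,W_2$ replaced by
$V_1=W_1-\theta'$ and $V_2=e^{2i\theta}W_2$. These potentials belong to
$L^2(J_T;H^3)$, and $V_1$ has zero mean in $x$. Put
$\eta=-iG(ve^{i\theta}\mu\psi)$. By \eqref{coef},
$(k\pi)^3(\mu\psi)_k=b_k(\psi)+r_k$ with
$\sum_k\|r_k\|^2_{L^2(J_T)}<\infty$, so $v\mapsto\eta(T)+i\LL[\beta]v$ is a
Hilbert--Schmidt operator. By \eqref{smooth} and Gronwall's inequality,
$$
 \|e^{i\theta}\xi-\eta\|_{C(J_T;H)}\le C\|G(V_1\eta+V_2\bar\eta)\|_{C(J_T;H)}.
$$
It remains to show that the right-hand side tends to zero along any sequence
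$v^n\rightharpoonup0$. Let $\eta^n$ be the corresponding functions.

\smallskip
{\it Step 2. Approximation of the potentials.} We have
$(\eta^n(t))_k=e^{-i\la_kt}h^n_k(t)$, where
$$
 h^n_k(t)=-i\int_0^te^{i\la_ks+i\theta}v^n(\mu\psi)_k\dd s.
$$
The total variation of $h^n_k$ is at most $Ck^{-3}$, and $h^n_k\to0$ uniformly
on $J_T$ for each $k$. Hence $\eta^n\to0$ in $C(J_T;H^2)$, while $\eta^n$ is
bounded in $C(J_T;H)$. From \eqref{smooth} and the inequality
$\|wf\|_{H^3}\le C\|w\|_{L^\infty}\|f\|_{H^3}+C\|w\|_{H^3}\|f\|_{H^2}$, we get
$$
 \limsup_{n\to\infty}\|G(V\eta^n)\|_{C(J_T;H)}\le C\|V\|_{L^2(J_T;L^\infty)},
 \qquad V\in L^2(J_T;H^3),
$$
and likewise for $\bar\eta^n$. By density in $L^2(J_T;C(\bar I))$, we may
therefore assume that each $V_j$ has the form $a(t)\cos(m\pi x)$ with
$a\in C^1$, where $m\ge1$ for $V_1$ and $m\ge0$ for $V_2$.

\smallskip
{\it Step 3. Non-resonance.} For $k>m$, the $k$-th coefficient of
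$G(V_1\eta^n)(t)$ is
$$
 \frac12e^{-i\la_kt}\sum_\pm\int_0^te^{i(\la_k-\la_{k\pm m})s}
 a(s)h^n_{k\pm m}(s)\dd s.
$$
As $|\la_k-\la_{k\pm m}|\ge k$, an integration by parts bounds it by
$Ck^{-4}$, uniformly in $n$ and $t$. Each coefficient also tends to zero
uniformly in $t$, so $G(V_1\eta^n)\to0$ in $C(J_T;H)$. The term
$G(V_2\bar\eta^n)$ is treated in the same way, with the frequencies
$\la_k+\la_{k\pm m}$.
\end{proof}

For $\chi=(\chi_1,\chi_2)\in C^1(J_T;\C^2)$, the formula
$$
 P_\chi y=2\Re\sum_{k\ge1}y_k\chi_k(t)e^{-i\la_kt}
$$
defines a bounded operator from the complex sequences in $\ell^2$ to
$L^2(J_T;\R)$, by the dual form of \eqref{bessel}.

\begin{lemma}\label{L:diag}
For any $\beta\in C(J_T;\C^2)$, the operator $\LL[\beta]P_\chi:\ell^2\to H$ is
a compact perturbation of
$$
 y\mapsto\sum_{k\ge1}\frac{e^{-i\la_kT}y_k\phi_k}{(k\pi)^3}
 \int_0^T\chi_k\beta_k\dd t.
$$
\end{lemma}

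\begin{proof}
The difference is linear in $\beta$ and has norm at most
$C\|\beta\|_{L^\infty}$, so we can take $\beta\in C^1$. In the orthonormal
basis $(k\pi)^{-3}e^{-i\la_kT}\phi_k$, the coefficients of $y_l$ and
$\bar y_l$ in the difference are
$$
 \int_0^T\beta_k\chi_le^{i(\la_k-\la_l)t}\dd t\quad(l\ne k)
 \qquad\text{and}\qquad\int_0^T\beta_k\bar\chi_le^{i(\la_k+\la_l)t}\dd t.
$$
They are $O(|k^2-l^2|^{-1})$ and $O((k^2+l^2)^{-1})$, hence square summable in
$(k,l)$.
\end{proof}

\begin{corollary}\label{C:fred}
If neither $b_1(\psi(t))$ nor $b_2(\psi(t))$ vanishes identically on $J_T$,
then the image of $L$ is closed and has finite codimension in $H$.
\end{corollary}

\begin{proof}
Take $\beta$ from \eqref{beta} and $\chi$ with $\int_0^T\chi_k\beta_k\dd t=1$.
Then $LP_\chi$ is the sum of an isomorphism and a compact operator.
\end{proof}

\subsection{Identities that hold for all controls}\label{S:1.2}

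We need the following known unique continuation property. It follows from the
Carleman estimate of Baudouin and Puel~\cite{BP-02} for $i\p_t+\p_{xx}^2$ with
boundary observation, the term $C|w|$ being absorbed for large values of the
parameter.

\begin{lemma}\label{L:uc}
Let $J$ be a time interval, and let
$w\in C(J;H^2(x_1,x_2))\cap C^1(J;L^2(x_1,x_2))$ vanish at $x_1$ and $x_2$ and
satisfy $|i\p_tw+\p_{xx}^2w|\le C|w|$. If $\p_xw$ vanishes on
$J\times\{x_1\}$ or on $J\times\{x_2\}$, then $w=0$.
\end{lemma}

The conclusion also holds if $w=0$ on $J\times I'$ for an open subinterval
$I'$: apply the lemma on both sides of a point of $I'$.

In the next two lemmas, $\psi_0\in\Sigma$ and $\zeta_0\in H$ are fixed, and
with each control $u$ we associate
\begin{equation}\label{pair}
 \psi(t)=\Psi_t(\psi_0,u),\qquad\zeta(t)=\p_\psi\Psi_t(\psi_0,u)\zeta_0.
\end{equation}
Linearising the identity $\p_t|\psi|^2+2\p_x\Im(\bar\psi\p_x\psi)=0$, we obtain
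\begin{equation}\label{cont}
 \p_t\varrho+\p_x\mathsf j=0,\qquad\varrho=\Re(\psi\bar\zeta),\quad
 \mathsf j=\Im(\bar\psi\p_x\zeta+\bar\zeta\p_x\psi).
\end{equation}
Given $\tau>0$, let $\NN$ be the space of those $f\in C(\bar I;\R)$ for which
$\int_If\varrho(t)\dd x=0$ for every control and every $t\in[0,\tau)$ in the
interval of existence.

\begin{lemma}\label{L:br}
If $f\in\NN\cap C^1(\bar I)$ and $g\in\QQ$, then $f'g'\in\NN$.
\end{lemma}

\begin{proof}
By \eqref{cont}, $\int_If'\mathsf j(t)\dd x=0$ for all $u$ and $t$ as above.
Multiplication of $\psi$ and $\zeta$ by $e^{ig}$ changes $\mathsf j$ into
$\mathsf j+2g'\varrho$. It suffices to continue $u$ after time $t$ by the
control $u^\de$ of Proposition~\ref{P:wp}(iv) and to let $\de\to0$.
\end{proof}

The asymmetry of $\mu$ enters through the following lemma.

\begin{lemma}\label{L:kick}
Assume {\rm(H$_1$)}. Let $J\subset(0,\infty)$ be a bounded open interval,
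$a:\R\to\C$ an affine function, and $c\in\C$. Suppose that, for every control,
$$
 z=\zeta-a(t)\psi-c\tilde\psi\quad\text{satisfies}\quad
 \p_xz(t,1)=0,\quad t\in J.
$$
Then $c=0$, and for $u=0$ we have $\mu'(\zeta-a\psi)=0$ on $J\times I$.
\end{lemma}

\begin{proof}
{\it Step 1. A large impulse.} Fix $t_0\in J$, and let $(\psi^0,\zeta^0)$ be
the value of \eqref{pair} at $t_0$ for $u=0$. Let $K\ge1$ be a real parameter
tending to infinity. By Proposition~\ref{P:wp}(iv), there is a control
supported in an interval $[t_0,t_K]$, $t_K\le t_0+1/K$, such that
\begin{equation}\label{kick}
 (\psi,\zeta)(t_K)=e^{iK\mu}(\psi^0,\zeta^0)+o(1)\quad\text{in }H^1.
\end{equation}
Fix $M\ge1$ and put $\Delta=[t_K,t_K+M/K]$, which lies in $J$ for large $K$.
The control vanishes on $\Delta$. Below, $C$ is independent of $K$ and $M$,
and
$$
 |f|_K=\|f\|+K^{-1}\|\p_xf\|,\qquad
 |f|_{K,r}=\|f\|_{L^r(\Delta\times I)}+K^{-1}\|\p_xf\|_{L^r(\Delta\times I)}.
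$$

{\it Step 2. The nonlinearity is negligible.} The conservation of mass and
energy and the inequality $\|f\|_{L^\infty}^2\le2\|f\|\|\p_xf\|$ give
$|\psi|_K\le C$ and $\|\psi\|^2_{L^\infty}\le CK$ on~$\Delta$. It follows that
$$
 |F(\psi)|_K\le CK,\qquad|W_1\zeta+W_2\bar\zeta|_K\le CK|\zeta|_K.
$$
By Gronwall's inequality, $|\zeta|_K\le C_M$ on $\Delta$, so the integrals of
both left-hand sides over $\Delta$ are at most $C_M$. We now use the estimate
\begin{equation}\label{str}
 \|e^{it\p_{xx}^2}f\|_{L^4(\Delta\times\T)}
 \le C|\Delta|^{1/8}\|f\|_{L^2(\T)},\qquad|\Delta|\le1,
\end{equation}
which is Bourgain's embedding $X^{0,3/8}\subset L^4$ from~\cite{B-93} applied
to a free solution with a time cutoff of length $|\Delta|$. We apply it to the
odd extensions and to their derivatives. Duhamel's formula and Minkowski's
inequality give $|\psi|_{K,4}+|\zeta|_{K,4}\to0$. Hence $|z|_{K,4}\to0$, and
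by H\"older's inequality the function
$$
 h=i\p_tz-Az=W_1\zeta+W_2\bar\zeta-aF(\psi)-cF(\tilde\psi)-ia'\psi
$$
satisfies $|h|_{K,4/3}\to0$. The dual form of \eqref{str} then yields
\begin{equation}\label{free}
 \sup_{t\in\Delta}\big|z(t)-e^{-i(t-t_K)A}z(t_K)\big|_K\to0.
\end{equation}

{\it Step 3. Observation from the boundary.} Integration by parts gives
$$
 \frac{\textup d}{\textup dt}\Im\int_Ix\bar z\p_xz\dd x
 =2\|\p_xz\|^2-|\p_xz(t,1)|^2+\Re\int_Ih\,(2x\p_x\bar z+\bar z)\dd x.
$$
The boundary term is zero by assumption. Integrate over $\Delta$ and divide by
$K$. The last term contributes at most $2|h|_{K,4/3}|z|_{K,4}=o(1)$. Since
$|z(t_K)|_K\le C$, we deduce from \eqref{free} that
$$
 2M\limsup_{K\to\infty}K^{-2}\|\p_xz(t_K)\|^2\le C.
$$
As $M$ is arbitrary, $K^{-1}\p_xz(t_K)\to0$ in $L^2$. In view of \eqref{kick},
this means that
\begin{equation}\label{osc}
 c\,\tilde\mu'\,\tilde\psi^0e^{iK(\tilde\mu-\mu)}\to
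 \mu'\big(\zeta^0-a(t_0)\psi^0\big)\quad\text{in }L^2.
\end{equation}

{\it Step 4. Conclusion.} Comparing \eqref{osc} for $K$ and $K+s$, we get
$c\tilde\mu'\tilde\psi^0(e^{is(\tilde\mu-\mu)}-1)=0$ for all $s\in\R$. After
reflection, and since $t_0$ is arbitrary, the uncontrolled solution satisfies
$c\mu'(\mu-\tilde\mu)\psi=0$ on $J\times I$. The function
$\mu'(\mu-\tilde\mu)$ is not identically zero. Indeed, otherwise
$\tilde\mu'(\mu-\tilde\mu)=0$ as well, so $(\mu-\tilde\mu)^2$ is constant, and
it vanishes at $x=1/2$. Thus $c\ne0$ would force $\psi$ to vanish on a set
$J\times I'$, contrary to Lemma~\ref{L:uc} and $\|\psi\|=1$. Hence $c=0$, and
\eqref{osc} gives the second assertion.
\end{proof}

A state $\varphi$ is called \emph{non-degenerate} if
$b_1(\varphi)b_2(\varphi)\ne0$.

\begin{lemma}\label{L:nd}
For any $\psi_0\in\Sigma$ and $\e>0$, there is $t\in(0,\e)$ such that
$\aA_t(\psi_0)$ contains a non-degenerate state.
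\end{lemma}

\begin{proof}
Assume (H$_2$). By Lemma~\ref{L:uc}, the uncontrolled solution passes, at an
arbitrarily small time, through a state $\varphi$ with $\varphi'(1)\ne0$. The
value of $b_1b_2$ at $e^{is\cos(\pi x)}\varphi$ is
$$
 8\big(e^{2is}\mu'(0)^2\varphi'(0)^2-e^{-2is}\mu'(1)^2\varphi'(1)^2\big).
$$
It is non-zero for some $s$, and Proposition~\ref{P:wp}(iv) applies.

Assume (H$_1$), and suppose that the lemma is false. For each $t\in(0,\e)$,
the product of the two analytic functions $u\mapsto b_k(\Psi_t(\psi_0,u))$,
$k=1,2$, is zero, so one of them vanishes identically. The two corresponding
sets of times are closed in $(0,\e)$ and cover it, so one contains an open
interval $J$. Thus, for some $k$, the hypothesis of Lemma~\ref{L:kick} holds
with $\zeta_0=0$, $a=1$, and $c=(-1)^k\mu'(0)/\mu'(1)$. We get $\mu'\psi=0$ on
$J\times I$ for $u=0$, which contradicts Lemma~\ref{L:uc}.
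\end{proof}

\subsection{Exact controllability}\label{S:1.3}

\begin{proof}[Proof of Proposition~\ref{P:acc}]
{\it Step 1. A trajectory of minimal corank.} Consider the pairs $(T',u)$ with
$T'\in(0,T)$ for which the solution exists on $J_{T'}$. The \emph{corank} of
such a pair is the codimension in $H$ of the image $\RR$ of
$\p_u\Psi_{T'}(\psi_0,u)$. It is at least $1$, as $\RR$ is tangent to
$\Sigma$. By Lemma~\ref{L:nd} and Corollary~\ref{C:fred}, its minimum $m$ is
finite. We must show that $m=1$; the last assertion of the proposition then
follows from the local surjection theorem.

Recall that the image of a bounded operator is closed if it has finite
codimension, and that small perturbations of the operator do not increase this
codimension. Moreover, if a trajectory ending at $\psi_*$ is continued by a
control $u$ for a time $t$, then the new image is
\begin{equation}\label{sum}
 \p_\psi\Psi_t(\psi_*,u)\RR+\p_u\Psi_t(\psi_*,u)L^2(J_t;\R^q).
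\end{equation}
Since $\p_\psi\Psi_t$ is an isomorphism of $H$, continuation does not increase
the corank either. By Lemma~\ref{L:nd}, there is thus a pair of corank $m$
whose endpoint $\psi_*$ is non-degenerate. For large $n$ we have
$\RR+\Pi_nH=H$, so $(1-\Pi_n)\Psi_{T'}(\psi_0,\cdot)$ is a submersion onto
$(1-\Pi_n)H$ at this control. After a small change of the control, we may
therefore assume in addition that $\psi_*$ is a sine polynomial.

Move the origin of time to $T'$, and fix $\tau\in(0,T-T')$ such that the
uncontrolled solution issued from $\psi_*$ exists on $J_\tau$. The first
summand in \eqref{sum} has codimension $m$, so minimality gives
\begin{equation}\label{incl}
 \p_u\Psi_t(\psi_*,u)L^2(J_t;\R^q)\subset\p_\psi\Psi_t(\psi_*,u)\RR
\end{equation}
for every $t\le\tau$ and every $u$ for which the solution exists. Let
$\zeta_*\in H^{-3}_{(0)}$ satisfy $\omega(\RR,\zeta_*)=0$. Our goal is to
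prove that $\zeta_*\in i\R\psi_*$.

\smallskip
{\it Step 2. Regularity of $\zeta_*$.} Take $u=0$. Then $\psi$ is smooth on
$J_\tau\times\T$, and $W_1,W_2$ are smooth and even. The homogeneous equation
\eqref{lin} is therefore well posed in both time directions in each
$H^s_{(0)}$, $s\in\R$. Let $\zeta\in C(J_\tau;H^{-3}_{(0)})$ be its solution
with $\zeta(0)=\zeta_*$. By density, \eqref{dual} with $v=0$ remains true for
this $\zeta$. Put $\sigma=\tau/2$ and
$\Lambda_t=\p_u\Psi_\sigma(\psi(t),0)$, $t\in J_\sigma$. By \eqref{incl}, the
functional $\omega(\cdot,\zeta(t+\sigma))$ vanishes on the image of
$\Lambda_t$.

The family $\Lambda_t$ is $C^\infty$ in the operator norm. By
Corollary~\ref{C:fred}, for large $n$ the operator $(v,y)\mapsto\Lambda_tv+y$
from $L^2(J_\sigma;\R^q)\times\Pi_nH$ to $H$ is onto at $t=0$. Hence it has a
right inverse $\xi\mapsto(X_t\xi,Y_t\xi)$ which is $C^\infty$ in $t\in J_\e$,
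for some $\e>0$. We obtain
$$
 \omega(\xi,\zeta(t+\sigma))=\omega(Y_t\xi,\Pi_n\zeta(t+\sigma)),
 \qquad\xi\in H,\quad t\in J_\e.
$$
If $\zeta:[\sigma,\sigma+\e]\to H^{-3}_{(0)}$ is of class $C^l$, then
$\Pi_n\zeta$ is of class $C^{l+1}$ by the equation, and so is $\zeta$ by this
identity. Thus $\zeta\in C^\infty([\sigma,\sigma+\e];H^{-3}_{(0)})$. Using
repeatedly the equality $A\zeta=i\p_t\zeta-W_1\zeta-W_2\bar\zeta$, we get
$\zeta(\sigma)\in H^\infty_{(0)}$, and hence $\zeta_*\in H^\infty_{(0)}$.

We can now define $(\psi,\zeta)$ by \eqref{pair} for any control, with the
initial data $(\psi_*,\zeta_*)$. Relations \eqref{incl} and \eqref{dual} show
that
\begin{equation}\label{QN}
 \lag g\psi(t),\zeta(t)\rag_{L^2}=0\quad\text{for all $g\in\QQ$, all $u$, and
 all $t\in[0,\tau)$}
\end{equation}
in the interval of existence. In other words, $\QQ\subset\NN$.

\smallskip
{\it Step 3. The case {\rm(H$_2$)}.} For $g=\cos(\pi x)$, the operation
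$f\mapsto f'g'$ acts on polynomials in $y=\cos(\pi x)$ as
$\pi^2(1-y^2)\p_y$. Starting from $y$, it produces multiples of $1-y^2$ of
every degree $\ge2$. By Lemma~\ref{L:br} and the Weierstrass theorem,
$\varrho=0$, and then $\mathsf j=0$ by \eqref{cont}. Away from the finitely
many zeros of $\psi_*$, we thus have $\zeta_*=i\vartheta\psi_*$ with
$\vartheta$ real and $\vartheta'|\psi_*|^2=\mathsf j(0)=0$. As $\zeta_*$ is
smooth and the zeros have finite order, $\vartheta$ takes the same value on
both sides of each zero. So $\zeta_*\in i\R\psi_*$.

\smallskip
{\it Step 4. The case {\rm(H$_1$)}: second variation.} Fix any control $u$ on
$J_\sigma$. By Lemma~\ref{L:nd}, we can extend it to $J_{\sigma'}$, with
$\sigma<\sigma'<\tau$, so that $\psi(\sigma')$ is non-degenerate. Consider the
objects $L,\theta,\beta$ of Section~\ref{S:1.1} on the interval $J_\sigma$ for
the trajectory $\Psi_t(\psi_*+\e\zeta_*,u)$. We keep these letters for their
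values at $\e=0$ and denote by a dot their derivatives at $\e=0$. We claim
that
\begin{equation}\label{rank}
 \dim\dot L(\ker L)<\infty.
\end{equation}
Indeed, take $v\in L^2(J_\sigma;\R)$, extended by zero, and add $sv(t)\mu$ to
the potential $\lag u,Q\rag$. Let $\xi$ and $\eta$ be the derivatives of
$\psi$ and $\zeta$ at $s=0$. Then $\xi(\sigma)=Lv$ and, by the symmetry of
second derivatives, $\eta(\sigma)=\dot Lv$. If $Lv=0$, then $\xi=0$ on
$[\sigma,\sigma']$. On that interval, $\eta$ therefore solves the homogeneous
equation \eqref{lin}, and the derivative of \eqref{QN} in $s$ reads
$\lag\mu\psi,\eta\rag_{L^2}=0$. By \eqref{dual} and Corollary~\ref{C:fred},
both applied on $[\sigma,\sigma']$, the vector $\eta(\sigma')$ belongs to a
finite-dimensional space independent of $v$. The same is then true of
$\eta(\sigma)$, which proves \eqref{rank}.

The image of $L$ is closed, because $\psi_*$ is non-degenerate. Hence, if
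$Lv_l\to0$, the component of $v_l$ orthogonal to $\ker L$ tends to zero.
Together with \eqref{rank}, this shows that
\begin{equation}\label{impl}
 v_l\rightharpoonup0\ \text{ and }\ Lv_l\to0\quad\Longrightarrow\quad
 \dot Lv_l\to0.
\end{equation}
The compact operators form a closed subspace, so we can differentiate the
assertion of Lemma~\ref{L:comp} in $\e$. Modulo compact operators,
$$
 L=-ie^{-i\theta(\sigma)}\LL[\beta],\qquad
 \dot L=-ie^{-i\theta(\sigma)}\LL[\dot\beta]-i\dot\theta(\sigma)L.
$$
Let $k\in\{1,2\}$, $\chi\in C^1(J_\sigma;\C)$, and
$v_l=2\Re(\chi e^{-i\la_lt})$, where $l\to\infty$ with the parity of $k$. By
Lemma~\ref{L:diag}, implication \eqref{impl} becomes
$$
 \int_0^\sigma\chi\beta_k\dd t=0\quad\Longrightarrow\quad
 \int_0^\sigma\chi\dot\beta_k\dd t=0.
$$
Consequently, $\dot\beta_k=c_k\beta_k$ on $J_\sigma$ for some $c_k\in\C$. As
$p=1$ and the mass is conserved, $\dot\theta(t)=\gamma t$ with
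$\gamma=4\kappa\lag\psi_*,\zeta_*\rag_{L^2}$. We arrive at
\begin{equation}\label{trace}
 b_k(\zeta(t))=(c_k-i\gamma t)\,b_k(\psi(t)),\qquad t\in J_\sigma,\quad k=1,2.
\end{equation}
Taking $t=0$, we see that $c_k=b_k(\zeta_*)/b_k(\psi_*)$ does not depend on
$u$.

\smallskip
{\it Step 5. The case {\rm(H$_1$)}: conclusion.} We have
$$
 (b_2-b_1)(\varphi)=4\sqrt2\,\mu'(1)\varphi'(1),\qquad
 (b_2+b_1)(\varphi)=4\sqrt2\,\mu'(0)\tilde\varphi'(1).
$$
The difference of the two equalities \eqref{trace} is therefore the hypothesis
of Lemma~\ref{L:kick}, with $J=(0,\sigma)$ and
$$
 a(t)=\alpha-i\gamma t,\qquad\alpha=\frac{c_1+c_2}2,\qquad
 c=\frac{(c_2-c_1)\mu'(0)}{2\mu'(1)}.
$$
Thus, for $u=0$, we have $\zeta=a\psi$ on $J_\sigma\times(x_0,1)$ for some
$x_0<1$. Inserting this in the homogeneous equation \eqref{lin} at $t=0$, we
find
$$
 \gamma\psi_*=2\kappa(\Re\alpha)|\psi_*|^2\psi_*\quad\text{on }(x_0,1).
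$$
Since $x=1$ is an isolated zero of $\psi_*$, it follows that $\gamma=0$ and
$\kappa\Re\alpha=0$. Then $\alpha\psi$ solves the homogeneous equation on the
whole of $I$, and Lemma~\ref{L:uc} applied to $\zeta-\alpha\psi$ gives
$\zeta_*=\alpha\psi_*$. Finally, $(\mu')^2\in\NN$ by Lemma~\ref{L:br}, so
$(\Re\alpha)\|\mu'\psi_*\|^2=0$. Hence $\alpha\in i\R$, as required.
\end{proof}

\section{Proof of the Main Theorem}\label{S:2}

\subsection{Controllability in large time}\label{S:2.1}

In this subsection, $p=1$. By Proposition~\ref{P:wp} and reversibility, each
$\Psi_T(\cdot,u)$ is a homeomorphism of $\Sigma$. We denote by $S_t$,
$t\in\R$, the uncontrolled flow. The following recurrence property is proved
in Section~\ref{S:3.2}.

\begin{proposition}\label{P:rec}
For any non-empty open set $U\subset\Sigma$ and any $t>0$, there is an integer
$n\ge1$ such that $S_{nt}U\cap U\ne\varnothing$.
\end{proposition}

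It will allow us to follow the uncontrolled flow backwards. The next lemma
passes from there to the controlled flows.

\begin{lemma}\label{L:back}
Let $\CC\subset\Sigma$ be a closed set which is mapped into itself by all the
mappings $\Psi_T(\cdot,u)$ and $S_{-T}$, $T>0$. Then it is also mapped into
itself by the inverse of each $\Psi_T(\cdot,u)$.
\end{lemma}

\begin{proof}
{\it Step 1. Approximate inversion on a short interval.} Fix $T$ and $u$, and
divide $J_T$ into $n$ consecutive intervals $I_1,\dots,I_n$ of length
$\de=T/n\le1$. Let $U^s_l$, $|s|\le1$, be the flow across $I_l$ with the
control $su$, and put $\e_l=\de^{1/4}\|u\|_{L^2(I_l)}$. On bounded subsets of
$H$, uniformly in $n$ and $l$,
\begin{equation}\label{der}
 \p_\psi^{\,j}\p_s^{\,k}U_l^s=O(\e_l^k),\qquad j+k\le2.
\end{equation}
Indeed, the derivatives of the solution satisfy \eqref{lin} with suitable
sources. For $\p_s\psi$ the source is $\lag u,Q\rag\psi$, for $\p_s^2\psi$ it
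is $2\lag u,Q\rag\p_s\psi+F''(\psi)(\p_s\psi,\p_s\psi)$, and the others are
similar; so \eqref{der} follows from \eqref{smooth} and Gronwall's inequality.
Now put $Z_l^s=S_{-\de}\circ U_l^{-s}\circ S_{-\de}$ and
$h(s)=U_l^s(Z_l^s\varphi)$. As $U_l^0=S_\de$, we have $h(0)=\varphi$, and the
two terms in $h'(0)$ cancel. By \eqref{der}, $h''=O(\e_l^2)$. Hence, on
bounded sets,
\begin{equation}\label{loc}
 \|U_l^1(Z_l^1\varphi)-\varphi\|_{(3)}\le C\e_l^2.
\end{equation}

{\it Step 2. Summation of the errors.} Given $\varphi\in\CC$, define
$\varphi_n=\varphi$ and $\varphi_{l-1}=Z_l^1\varphi_l$. All these points
belong to $\CC$. Let $B_{j,l}=(U_l^1\circ\dots\circ U_{j+1}^1)^{-1}$, with
$B_{j,j}$ the identity. By Proposition~\ref{P:wp}(iii) and reversibility,
these mappings are bounded and Lipschitz on bounded sets, uniformly in
$j,l,n$. We have
$$
 \varphi_j-B_{j,n}\varphi=\sum_{l=j+1}^n
 \big(B_{j,l}(U_l^1Z_l^1\varphi_l)-B_{j,l}\varphi_l\big).
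$$
If $\|\varphi_l-B_{l,n}\varphi\|_{(3)}\le1$ for all $l>j$, then \eqref{loc}
gives
$$
 \|\varphi_j-B_{j,n}\varphi\|_{(3)}\le C\sum_l\e_l^2
 =C\de^{1/2}\|u\|^2_{L^2(J_T)}.
$$
For large $n$ this is at most $1$, so by downward induction the estimate holds
for every $j$. Taking $j=0$ and $n\to\infty$, we see that
$\Psi_T(\cdot,u)^{-1}\varphi$ is a limit of points of $\CC$.
\end{proof}

\begin{proof}[Proof of part {\rm(a)} of the Main Theorem]
{\it Step 1. Density.} Assume \eqref{0.3}. Reflecting the interval if
necessary, we have $Q'(1)\ne0$. A vector space is not the union of two proper
subspaces, so there is $\mu\in\QQ$ with $\mu'(1)\ne0$ and $\mu\ne\tilde\mu$.
Thus (H$_1$) holds.

Let $\OO(\psi_0)$ be the interior in $\Sigma$ of $\bigcup_{T>0}\aA_T(\psi_0)$,
and let $\CC$ be its closure. These sets are non-empty by
Proposition~\ref{P:acc}, and the homeomorphisms $\Psi_T(\cdot,u)$ map each of
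them into itself. If $U\subset\OO(\psi_0)$ is open and non-empty and $t>0$,
then by Proposition~\ref{P:rec} the set $S_{-t}U$ meets
$S_{(n-1)t}U\subset\OO(\psi_0)$ for some $n\ge1$. Hence
$S_{-t}\CC\subset\CC$, and Lemma~\ref{L:back} applies.

Take $\varphi\in\CC$. By Proposition~\ref{P:acc}, for some $T$ and $u$ the set
$\aA_T(\varphi)\subset\CC$ is a neighbourhood of $\Psi_T(\varphi,u)$. Its
preimage under $\Psi_T(\cdot,u)$ is a neighbourhood of $\varphi$, contained in
$\CC$ by Lemma~\ref{L:back}. So $\CC$ is open and closed in the connected
space $\Sigma$, and $\OO(\psi_0)$ is dense in $\Sigma$.

\smallskip
{\it Step 2. Exact controllability.} Given $\psi_0,\psi_1\in\Sigma$, Step~1
provides $\varphi\in\OO(\psi_0)$ such that $\bar\varphi\in\OO(\bar\psi_1)$. By
reversibility, $\psi_1$ is reachable from $\varphi$, and hence from $\psi_0$.

Next, choose $T'$ and an interior point $\varphi$ of $\aA_{T'}(\psi_0)$. For
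small $s\ge0$ we have $S_{-s}\varphi\in\aA_{T'}(\psi_0)$, so
$\varphi\in\aA_{T'+s}(\psi_0)$. Since $\psi_0$ is reachable from $\varphi$,
the additive semigroup $\{T:\psi_0\in\aA_T(\psi_0)\}$ contains an open
interval, and therefore a half-line. Thus $\psi_1\in\aA_T(\psi_0)$ for all
large $T$.

\smallskip
{\it Step 3. Necessity.} If $Q=\tilde Q$, then by uniqueness the solutions
issued from $\phi_1$ satisfy $\psi=\tilde\psi$, and $\phi_2$ cannot be
reached. If $Q'(0)=Q'(1)=0$, then multiplication by each $Q_j$ is bounded on
$H$, and the argument of~\cite{BMS-82} applies. Namely, let
$u_n\rightharpoonup u$ in $L^2(J_T;\R^q)$, and let $\psi_n,\psi$ be the
solutions issued from $\psi_0$. The functions $s\mapsto e^{isA}Q_j\psi(s)$ are
continuous in $H$, so $G(\lag u_n-u,Q\rag\psi)\to0$ in $C(J_T;H)$. By
Gronwall's inequality, $\psi_n\to\psi$ in $C(J_T;H)$. The sets
$\{\Psi_t(\psi_0,u):t\le N,\ \|u\|_{L^2(J_N)}\le N\}$ are thus compact, and by
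Baire's theorem they do not cover $\Sigma$.
\end{proof}

\begin{remark}\label{R:time}
Condition \eqref{0.3} allows $Q$ to be constant on an open interval $I'$. For
$\kappa=0$, the obstruction of Beschastnyi, Boscain, and
Sigalotti~\cite{BBS-21} then occurs. Indeed, if
$\chi\in C^\infty_c(I';\R)$ and $\|\chi\|=1$, the function
$t\mapsto|\int_I\psi(t)\chi\dd x|$ is Lipschitz with constant $\|\chi''\|$ for
every control. Going from $\chi$ to a state with $\int_I\psi\chi\dd x=0$
takes a time at least $\|\chi''\|^{-1}$.
\end{remark}

\subsection{Controllability in any time}\label{S:2.2}

Part~(b) of the Main Theorem is the case $p=1$ of the following result.

\begin{theorem}\label{T:small}
Let $p\ge1$ be an integer, $\kappa\in\R$, and $Q\in H^3(I;\R^q)$. Assume that
$|Q'(0)|+|Q'(1)|\ne0$ and $\cos(\pi x),\cos(2\pi x)\in\QQ$. Then the reachable
sets of Eq.~\eqref{nls} satisfy $\aA_T(\psi_0)=\Sigma$ for all $T>0$ and
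$\psi_0\in\Sigma$.
\end{theorem}

Let $\EE$ be the space of even functions in $C^\infty(\T;\R)$. We compare
\eqref{nls} with the equation
\begin{equation}\label{ext}
 i\p_t\psi=A\psi+F(\psi)+V(t,x)\psi,\qquad V(t,\cdot)\in\EE,
\end{equation}
in which the whole potential is at our disposal. The next proposition is
proved in Section~\ref{S:3.3}.

\begin{proposition}\label{P:sat}
Assume that $\cos(\pi x),\cos(2\pi x)\in\QQ$. Let $V$ and $\psi$ be smooth on
$J_T\times\T$ and satisfy \eqref{ext}, with $\psi(0)\in\Sigma$. Then $\psi(T)$
belongs to the closure of $\aA_T(\psi(0))$ in $H$.
\end{proposition}

Let $\Sigma_0$ be the set of states $\phi_1e^{r+i\vartheta}\in\Sigma$ with
$r,\vartheta\in\EE$. To join two of them, we prescribe the density and read
off the potential from the hydrodynamic form of the equation. This inversion
is familiar in density functional theory~\cite{vL-99}; the hydrodynamic form
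is used for semiclassical control in~\cite{CXZ-23}.

\begin{lemma}\label{L:mad}
The set $\Sigma_0$ is dense in $\Sigma$. For any
$\varphi_0,\varphi_1\in\Sigma_0$ and $T>0$, there are $V$ and $\psi$, smooth
on $J_T\times\T$, which satisfy \eqref{ext}, $\psi(0)=\varphi_0$, and
$\psi(T)=\varphi_1$.
\end{lemma}

\begin{proof}
A sine polynomial has the form $\phi_1P(\cos(\pi x))$ with a complex
polynomial $P$. After adding an arbitrarily small constant, $P$ has no zeros
on $[-1,1]$, and so has a smooth logarithm there. Normalising, we obtain the
density of $\Sigma_0$.

Write $\varphi_j=\rho_je^{i\vartheta_j}$ with $\rho_j=\phi_1e^{r_j}$. A smooth
odd function on $\T$ vanishes at $0$ and $1$, so its quotient by $\phi_1$ is
smooth and even. In particular,
$d_j=-\rho_j^{-2}(\rho_j^2\vartheta_j')'$ belongs to $\EE$. Choose a smooth
path $r:J_T\to\EE$ such that $(r,\p_tr)$ equals $(r_0,d_0)$ at $t=0$ and
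$(r_1,d_1)$ at $t=T$, and put $\rho=\phi_1e^r$. At both ends, $\|\rho(t)\|$
equals $1$ and has zero derivative. Subtracting $\log\|\rho(t)\|$ from $r$, we
can thus assume that $\|\rho(t)\|=1$ for all $t$.

The function $\int_0^x\rho\,\p_t\rho\dd y$ is then odd and $2$-periodic, and
it vanishes to third order at $x=0$ and $x=1$. Hence the formula
$$
 \p_x\vartheta=-\rho^{-2}\int_0^x\rho\,\p_t\rho\dd y
$$
defines a smooth path $\vartheta:J_T\to\EE$, up to a function of $t$. By the
choice of $d_j$, this function can be adjusted so that
$\vartheta(0)=\vartheta_0$ and $\vartheta(T)=\vartheta_1$. Then
$\psi=\rho e^{i\vartheta}$ solves \eqref{ext} with the smooth even potential
$$
 V=\rho^{-1}\p_{xx}^2\rho-\p_t\vartheta-(\p_x\vartheta)^2-\kappa\rho^{2p}.
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:small}]
After a reflection, if necessary, we can apply Proposition~\ref{P:acc} under
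(H$_2$). Let $\psi_0,\psi_1\in\Sigma$. Applying it to $\psi_0$ and
$\bar\psi_1$ and using reversibility, we find $T_0,T_1<T/2$ and non-empty open
sets $U_0,U_1\subset\Sigma$ such that $U_0\subset\aA_{T_0}(\psi_0)$ and
$\psi_1\in\aA_{T_1}(\varphi)$ for all $\varphi\in U_1$. Take
$\varphi_j\in U_j\cap\Sigma_0$. By Lemma~\ref{L:mad} and
Proposition~\ref{P:sat}, the set $\aA_{T-T_0-T_1}(\varphi_0)$ meets $U_1$.
Hence $\psi_1\in\aA_T(\psi_0)$.
\end{proof}

\section{Appendix}\label{S:3}

\subsection{Well-posedness of the NLS equation}\label{S:3.1}

We prove Proposition~\ref{P:wp}. Assertion (i) is Lemma~1 of~\cite{BL-10}; we
repeat the proof because the factor $T^{1/4}$ is needed in
Lemma~\ref{L:back}.

\smallskip
{\it Step 1. Proof of {\rm(i)}.} The entries of the Gram matrix of the
functions $e^{i\la_kt}$ in $L^2(J_T)$ are bounded by $\min\{T,|k-l|^{-2}\}$.
Schur's test gives
\begin{equation}\label{bessel}
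 \sum_{k\ge1}\Big|\int_0^Tg(t)e^{i\la_kt}\dd t\Big|^2
 \le C(T+T^{1/2})\|g\|^2_{L^2(J_T)}.
\end{equation}
Insert \eqref{coef} in the definition of $Gf$. The boundary terms are
estimated by \eqref{bessel}, and the integral term contributes at most
$T^{1/2}\|f\|_{L^2(J_T;H^3)}$. This proves \eqref{smooth}. The same bound on
subintervals shows that $t\mapsto e^{itA}Gf(t)$ is continuous in $H$.

\smallskip
{\it Step 2. Proof of {\rm(ii)}.} The equation reads
$\psi=e^{-itA}\psi_0-iG(F(\psi)+\lag u,Q\rag\psi)$. By (i), the right-hand
side is a continuous polynomial in $(\psi,\psi_0,u)$ with values in
$C(J_T;H)$, and it is a contraction on a ball when $T$ is small. Its
derivative $D$ with respect to $\psi$ satisfies
$$
 \|(D\xi)(t)\|_{(3)}^2\le C\int_0^t(1+|u|^2)\|\xi\|_{(3)}^2\dd s,
$$
so $1-D$ is invertible for any $T$. Uniqueness follows from Gronwall's
inequality, and openness and analyticity from the implicit function theorem.
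The $L^2$ norm is conserved because the potential is real. The continuation
criterion and the propagation of smoothness follow from the estimates
\begin{equation}\label{tame}
 \|F(\psi)\|_{(s)}\le C_s\|\psi\|_{L^\infty}^{2p}\|\psi\|_{(s)},\qquad s\ge1.
\end{equation}

{\it Step 3. Proof of {\rm(iii)}.} The energy
$E_1(\psi)=\|\p_x\psi\|^2+\frac\kappa2\|\psi\|_{L^4}^4$ satisfies
$$
 \frac{\textup d}{\textup dt}E_1(\psi)
 =-2\int_I\lag u,Q'\rag\Im(\bar\psi\p_x\psi)\dd x,
$$
and $\|\psi\|_{L^4}^4\le2\|\psi\|^3\|\p_x\psi\|$. This bounds the $H^1$ norm
on $J_T$, uniformly for bounded data. The bound in $H$ and the Lipschitz
property follow from \eqref{smooth}, \eqref{tame}, and Gronwall's inequality.

\smallskip
{\it Step 4. Proof of {\rm(iv)}.} The function $w(s)=\psi(\de s)$ satisfies
$$
 w(s)=e^{-i\de sA}\psi_0+i\int_0^se^{-i\de(s-r)A}\big(gw-\de F(w)\big)\dd r,
 \qquad s\le1,
$$
and $e^{isg}\psi_0$ solves the same equation with $\de=0$. On the space
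$H^2\cap H^1_0$, multiplication by $g$ is bounded, $F$ is Lipschitz on bounded
sets, and $e^{-i\de sA}$ tends to the identity uniformly on compact sets.
Gronwall's inequality and the continuation criterion show that $w$ exists up
to $s=1$ for small $\de$ and tends to $e^{isg}\psi_0$ in $H^2$. The same
argument applies to the homogeneous linearised equation.\qed

\subsection{Recurrence on the sphere}\label{S:3.2}

We prove Proposition~\ref{P:rec} by constructing an invariant measure. On the
circle and without the mass constraint, this is due to Zhidkov~\cite{Z-01};
for Gibbs measures with prescribed mass, see Oh and Quastel~\cite{OQ-13}.
Since $\Sigma$ is a null set for Zhidkov's measures, we give the argument.

We use the classical conservation laws of the periodic cubic equation
(see~\cite{FT-87,Z-01}). For each $k\ge2$, smooth solutions conserve a
quantity
$$
 E_k(\psi)=\|\psi\|_{(k)}^2+R_k(\psi),
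$$
where $R_k$ is the integral of a polynomial in $\psi$, $\bar\psi$, and their
derivatives of order at most $k-1$, with at most $2k-2$ derivatives in each
monomial. Thus $R_k$ is a continuous polynomial on $H^{k-1}_{(0)}$. By
density, $E_1,E_2,E_3$ are conserved in $H$. Using them successively, we see
that $\bigcup_{t\in\R}S_tB$ is bounded in $H$ whenever $B\subset\Sigma$ is.

\smallskip
{\it Step 1. Galerkin approximations.} Let $S^N_t$ be the flow of
$i\p_t\psi=A\psi+\Pi_NF(\psi)$ in $\Pi_NH$. It is Hamiltonian and conserves
the $L^2$ norm, so it preserves the Euclidean surface measure $\sigma_N$ on
$\Sigma\cap\Pi_NH$. Let $\varphi_N\in\Pi_NH$ converge to $\varphi$ in $H$.
Since $F$ is Lipschitz on bounded subsets of $H$, Duhamel's formula and
Gronwall's inequality show that $\psi_N(t)=S^N_t\varphi_N$ tends to
$S_t\varphi$ in $H$, locally uniformly in $t$. As $E_4$ is conserved by the
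full equation, and $\psi_N$ is orthogonal to the image of $1-\Pi_N$,
$$
 \frac{\textup d}{\textup dt}E_4(\psi_N)
 =R_4'(\psi_N)\big[i(1-\Pi_N)F(\psi_N)\big].
$$
The expression in brackets tends to zero in $H$, locally uniformly in $t$.
Hence
\begin{equation}\label{almost}
 E_4(S_t^N\varphi_N)-E_4(\varphi_N)\to0,\qquad t\in\R.
\end{equation}

{\it Step 2. The measure.} Let $\alpha$ be uniformly distributed on
$[0,2\pi]$, and let $y_k$, $k\ge2$, be complex Gaussian variables with
densities proportional to $\exp(-(\la_k^4-\la_1^4)|y_k|^2)$, all independent.
For $2\le N\le\infty$, on the event $\Omega_N=\{\sum_{k=2}^N|y_k|^2<1\}$, put
$$
 X_N=e^{i\alpha}\Big(1-\sum_{k=2}^N|y_k|^2\Big)^{1/2}\phi_1
 +\sum_{k=2}^Ny_k\phi_k.
$$
For finite $N$, the measure $\sigma_N$ is a multiple of the Lebesgue measure
in the coordinates $(\alpha,y_2,\dots,y_N)$, and
$\|X_N\|_{(4)}^2=\la_1^4+\sum_{k=2}^N(\la_k^4-\la_1^4)|y_k|^2$. The law of
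$X_N$ on $\Omega_N$ is therefore a multiple of
$\exp(-\|\psi\|^2_{(4)})\sigma_N$. Since $\E\sum_k\la_k^3|y_k|^2<\infty$, we
have $X_N\to X_\infty$ in $H$ almost surely on $\Omega_\infty$. Moreover,
$\mathbf 1_{\Omega_N}\to\mathbf 1_{\Omega_\infty}$ almost surely, because the
law of $\sum_k|y_k|^2$ has no atoms. Define a measure $\nu$ on $\Sigma$ by
$$
 \int f\dd\nu=\E\big[\mathbf 1_{\Omega_\infty}f(X_\infty)
 e^{-R_4(X_\infty)}\big].
$$
It is finite on bounded sets. It is positive on non-empty open sets, as the
Gaussian vector $\sum_{k\ge2}y_k\phi_k$ has full support in $(1-\Pi_1)H$.

\smallskip
{\it Step 3. Invariance and recurrence.} Let $f\ge0$ be a bounded continuous
function on $\Sigma$ with bounded support. The invariance of $\sigma_N$,
applied to the function $fe^{-E_4}$, gives
$$
 \E\big[\mathbf 1_{\Omega_N}f(S^N_tX_N)\,
 e^{E_4(X_N)-E_4(S_t^NX_N)}e^{-R_4(X_N)}\big]
 =\E\big[\mathbf 1_{\Omega_N}f(X_N)e^{-R_4(X_N)}\big].
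$$
Using \eqref{almost} and Fatou's lemma on the left and dominated convergence
on the right, we obtain $\int f\circ S_t\dd\nu\le\int f\dd\nu$. The same
inequality for $f\circ S_t$ and $-t$ shows that equality holds. By monotone
convergence, $\nu(S_tU)=\nu(U)$ for any bounded open set $U$. If $U$ is also
non-empty, the sets $S_{nt}U$, $n\ge0$, have the same positive measure and lie
in one bounded set. Two of them must intersect, which proves the
proposition.\qed

\subsection{Saturation property}\label{S:3.3}

We prove Proposition~\ref{P:sat}. The mechanism is the multiplicative version,
due to Duca and Nersesyan~\cite{DN-21}, of the method of Agrachev and
Sarychev~\cite{AS-06}; here it is implemented by averaging on a fixed time
interval. In this subsection, all the potentials take values in $\EE$ and
belong to $L^\infty(J_T;C^k(\T))$ for every $k$, and the initial data for
\eqref{ext} are in $\Sigma\cap H^\infty_{(0)}$. By \eqref{tame}, the solutions
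exist and stay in $H^\infty_{(0)}$ as long as they are bounded.

\begin{lemma}\label{L:av}
Let $\psi$ solve \eqref{ext} on $J_T$. Let $V_n$ be potentials, and let
$g_n:J_T\to\EE$ be continuous and piecewise affine, with $g_n(0)=g_n(T)=0$.
Suppose that $g_n$ and $Y_n=V_n-\p_tg_n+(\p_xg_n)^2$ are bounded in
$L^\infty(J_T;C^k(\T))$ for every $k$, and that $g_n\to0$ and $Y_n\to V$ as
distributions. Then, for large $n$, the solution $\psi_n$ with the potential
$V_n$ and $\psi_n(0)=\psi(0)$ exists on $J_T$, and $\psi_n(T)\to\psi(T)$
in~$H$.
\end{lemma}

\begin{proof}
The function $w_n=e^{ig_n}\psi_n$ satisfies
$$
 i\p_tw_n=Aw_n+i\big(2\p_xg_n\p_x+\p_{xx}^2g_n\big)w_n+Y_nw_n+F(w_n).
$$
Let $t_n$ be the first time at which $\|w_n\|_{L^\infty}$ reaches
$\|\psi\|_{L^\infty(J_T\times\T)}+1$, and $t_n=T$ if there is no such time.
The first-order term is a transport by a real vector field. So the energy
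estimates on $\T$ and \eqref{tame} bound $w_n$ and $\p_tw_n$ in every
$H^s(\T)$ on $[0,t_n]$, uniformly in $n$. By the Arzel\`a--Ascoli theorem, any
subsequence has a further one along which $t_n\to t_*$ and
$w_n(\min\{t,t_n\})$ converges in $C(J_T;H)$. The limit solves \eqref{ext} on
$[0,t_*]$, so it equals $\psi$ there. In particular, $w_n(t_n)\to\psi(t_*)$ in
$H$, which forces $t_n=T$ for large $n$. It remains to recall that
$w_n(T)=\psi_n(T)$.
\end{proof}

Let $\VV$ be the set of time-independent $V\in\EE$ such that, for every $T>0$
and every solution $\psi$ of \eqref{ext} on $J_T$, the state $\psi(T)$ lies in
the closure of $\aA_T(\psi(0))$. By Proposition~\ref{P:wp}(ii), approximate
reachability is transitive, with addition of the times. So the same conclusion
holds for potentials which are piecewise constant in time with values in
$\VV$. Lemma~\ref{L:av} with $g_n=0$ shows that $\VV$ is closed in
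$C^\infty(\T)$, and that Proposition~\ref{P:sat} follows once we know that
$\VV=\EE$. This is proved in three steps.

\smallskip
{\it Step 1.} We claim that
\begin{equation}\label{sat}
 V+\R g\subset\VV\quad\Longrightarrow\quad V+(g')^2\in\VV.
\end{equation}
Let $a$ be a continuous, piecewise affine, $1$-periodic function with
$a(0)=0$, $\int_0^1a=0$, and $\int_0^1a^2=1$. Put $g_n=a(nt/T)g$ and
$V_n=V+\p_tg_n$. Then $V_n$ is piecewise constant with values in $\VV$, and
$Y_n=V+a^2(nt/T)(g')^2$ tends weakly to $V+(g')^2$. Lemma~\ref{L:av} gives
\eqref{sat}.

\smallskip
{\it Step 2.} The space spanned by $\cos(\pi x)$ and $\cos(2\pi x)$ is
contained in $\VV$. By \eqref{sat} with $g=r\cos(\pi x)$, we have $V+c\in\VV$
for all $V$ in this space and all constants $c\ge0$. Adding a multiple of
$2\pi/T$ to the potential does not change $\psi(T)$, so negative $c$ are
allowed too. Thus $\EE_2\subset\VV$, where
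$\EE_n=\lspan_\R\{\cos(k\pi x):0\le k\le n\}$.

\smallskip
{\it Step 3.} Assume that $\EE_n\subset\VV$ for some $n\ge2$, and take
$g=r\cos(\pi x)+cr^{-1}\cos(n\pi x)$ with $c\in\R$. Then
$$
 (g')^2+\pi^2cn\cos((n+1)\pi x)-\pi^2c^2n^2r^{-2}\sin^2(n\pi x)\in\EE_n.
$$
Applying \eqref{sat} and letting $r\to\infty$, we get $\EE_{n+1}\subset\VV$.
The union of the spaces $\EE_n$ is dense in $\EE$, so $\VV=\EE$.\qed

\end{document}
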